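\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Exponential mixing of passive vectors with pressure]{Exponential mixing and Batchelor's law\\ for passive vectors with pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}
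\subjclass[2020]{35Q35, 37H15, 76F25}
\keywords{Passive vectors, pressure, exponential mixing, enhanced dissipation}

\begin{abstract}
We study a divergence-free vector field on $\T^d$ that is advected by a prescribed flow and kept incompressible by a pressure. Simulations by Kumar and Weber suggest that such a field can be mixed exponentially fast. We prove this, with one space-time smooth flow that works for all data and all viscosities. The flow alternates finitely many steady profiles with random amplitudes and phases, and it mixes exponentially if and only if the values of the profiles span $\R^d$. Under an irreducibility condition we also find the exact speed of the energy cascade, the dissipation time of every datum, and the constant in the cumulative Batchelor law. All three agree with those of a passive scalar.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

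An incompressible fluid loses its kinetic energy by first moving it to small scales. Two terms of the equations of motion take part in this transfer, advection and pressure, and far more is known about the first than about the second. The simplest model that retains both is the \emph{passive vector equation with pressure} on $\T^d=\R^d/(2\pi\Z)^d$, $d\ge2$,
\begin{equation}\label{eq:pv}
\begin{cases}
\partial_t v+(u\cdot\nabla)v+\nabla p=\nu\Delta v, &\text{in }(0,\infty)\times\T^d,\\
\nabla\cdot v=0, &\text{in }(0,\infty)\times\T^d,\\
v(0,\cdot)=v_0, &\text{in }\T^d.
\end{cases}
\end{equation}
Here $u$ is a given divergence-free velocity, $\nu\in[0,1]$ is the viscosity, and $v_0$ is mean-free. The system has the same energy balance as the Navier--Stokes equations, to which it reduces when $u=v$. It has been used in physics to test the influence of pressure on turbulent statistics \cite{AAR,AP}.

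In this paper we show that a large class of randomized flows mixes every solution of \eqref{eq:pv} exponentially fast, and we compute how quickly the energy travels towards the viscous scale.

\subsection{Mixing of passive vectors}
Let $H$ be the space of mean-free, divergence-free fields in $L^2(\T^d;\mathbb C^d)$, with norm $\|\cdot\|$ taken with respect to the normalised Lebesgue measure. For $s\in\R$ we write $H^s$ for the corresponding Sobolev space, with
\[
\|v\|_{H^s}^2=\sum_{k\in\Z^d\setminus\{0\}}|k|^{2s}|\widehat v(k)|^2 .
\]
When $\nu=0$ the energy $\|v(t)\|^2$ is constant, and mixing is measured by the decay of $\|v(t)\|_{H^{-s}}$ for $s>0$.

The mixing problem for \eqref{eq:pv} was posed by Kumar and Weber \cite{KW}. They prove lower bounds on negative Sobolev norms when $u$ is bounded in $W^{1,q}$. They also give numerical evidence that a bounded budget suffices for exponential decay, using a velocity that is optimised at each instant for the current state of $v$. To our knowledge, no flow has been shown to mix all solutions of \eqref{eq:pv} at an exponential rate.

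For passive scalars many such flows are available. They include solutions of the stochastic Navier--Stokes equations \cite{BBPS1,BBPS2}, Pierrehumbert's shears with random phases \cite{Pierre,BCZG,CIS}, randomized ABC flows \cite{CZNF}, and smooth random flows in every dimension \cite{Melzi}. The standard argument writes the scalar in terms of particle trajectories and proves geometric ergodicity for a pair of particles. Pseudodifferential methods for random scalar transport have been developed in \cite{BFPS,DD,ACF}. For \eqref{eq:pv} there is no representation by trajectories. The pressure is nonlocal, and it is as large as the strain $Du\,v$, so it cannot be made small by changing the amplitude of $u$.

\subsection{The energy cascade and the role of pressure}
A second question raised in \cite{KW} is whether the pressure favours or hinders the creation of small scales. The scalar theory gives a benchmark. In Batchelor's picture \cite{Batchelor,AFOG}, wave numbers grow like $\e^{\lambda t}$, where $\lambda$ is a Lyapunov exponent of the flow. The viscous wave number $\nu^{-1/2}$ is then reached at time $|\log\nu|/2\lambda$, and under a constant input of energy the modes $|k|\le N$ hold an amount proportional to $\log N$. For scalars advected by the stochastic Navier--Stokes equations, the last two predictions were proved up to multiplicative constants in \cite{BBPS2,BBPS3}.

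In the presence of pressure, enhanced and anomalous dissipation have been obtained from random advection concentrated on high Fourier modes \cite{Luo,HPZZ,Agresti}. There the mechanism is an eddy viscosity produced by the small scales of $u$. We keep $u$ smooth and fixed, so that all small scales in $v$ have to be generated by the dynamics.

\subsection{The random flow and main results}
Fix smooth, real, mean-free and divergence-free vector fields $u_1,\dots,u_m$ on $\T^d$, and a number $A>0$. For each $j$ choose $0\le\chi_j\in C_c^\infty((\frac{j-1}m,\frac jm))$ with integral one. Let the amplitudes $a_{n,j}$ be uniform in $[-A,A]$ and the phases $\alpha_{n,j}$ be uniform in $\T^d$, all independent. We set
\begin{equation}\label{eq:u}
u(t,x)=\sum_{n=0}^\infty\sum_{j=1}^m a_{n,j}\,\chi_j(t-n)\,u_j(x+\alpha_{n,j}).
\end{equation}
Every space-time derivative of $u$ is bounded by a deterministic constant. In particular, the Jacobian matrix satisfies $|Du|\le L$ in operator norm, for a constant $L>0$ that we fix from now on. We use two conditions on the profiles.
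\begin{enumerate}
\item[(S)] \emph{Spanning.} The vectors $u_j(x)$, with $x\in\T^d$ and $1\le j\le m$, span $\R^d$.
\item[(I)] \emph{Irreducibility.} No subspace of $\R^d$ other than $\{0\}$ and $\R^d$ is invariant under all the matrices $Du_j(x)^\top$.
\end{enumerate}
Condition (I) implies (S), since $\xi\cdot u_j\equiv0$ gives $Du_j^\top\xi\equiv0$. It holds for the sine shears $u_j=\sin(x_{j+1})\,\mathbf e_j$, with indices modulo $d$. It also holds for the single cellular flow $u_1=(\sin x_2,\sin x_1)$, and for the profiles
\[
(\sin x_3,\cos x_3,0),\qquad(0,\sin x_1,\cos x_1),\qquad(\cos x_2,0,\sin x_2).
\]
In the last case \eqref{eq:u} is, up to a change of time, the randomized ABC flow of \cite{CZNF}. Our first result decides exactly which profiles produce an exponential mixer.

\begin{theorem}\label{thm:mixing}
Assume {\rm(S)}, and let $s>0$ and $q\ge1$. There are a deterministic $\gamma>0$ and a random constant $C_\omega$, with $\E\,C_\omega^q<\infty$, such that almost surely the solution of \eqref{eq:pv} satisfies
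\begin{equation}\label{eq:mixing}
\|v(t)\|_{H^{-s}}\le C_\omega\,\e^{-\gamma t}\|v_0\|_{H^s}
\end{equation}
for all $\nu\in[0,1]$, all $v_0\in H^s$ and all $t\ge0$.

If {\rm(S)} fails and $\nu=0$, there is $c>0$ such that, for every realisation and every $t\ge0$,
\[
\sup_{\|v_0\|_{H^s}=1}\|v(t)\|_{H^{-s}}\ge c\,(1+t)^{-2s(d-1)}.
\]
\end{theorem}

The proof is given in Section \ref{sec:mixing}. Neither $C_\omega$ nor the exceptional null set depends on $\nu$, so a typical realisation of \eqref{eq:u} serves all viscosities at once. The theorem has the following consequences.

\begin{corollary}\label{cor:main}
Assume {\rm(S)}, and let $s\in(0,1]$ and $q\ge1$. After enlarging $C_\omega$, still with $\E\,C_\omega^q<\infty$, the following hold almost surely for all $t\ge0$.
\begin{itemize}
\item Creation of small scales $(\nu=0)$: for every $0\ne v_0\in H^s$,
\[
\|v(t)\|_{H^s}\ge\frac{\e^{\gamma t}\|v_0\|^2}{C_\omega\|v_0\|_{H^s}},
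\qquad
\|v(t)\|_{H^{-s}}\ge\e^{-sLt}\|v_0\|_{H^{-s}} .
\]
\item Enhanced dissipation $(\nu>0)$: for every $v_0\in H$,
\[
\|v(t)\|\le C_\omega\,\nu^{-s}\e^{-\gamma t}\|v_0\| .
\]
\end{itemize}
\end{corollary}

Since $u$ is bounded in every Sobolev space, this confirms the exponential mixing observed in \cite{KW}. The lower bound on the $H^{-s}$ norm uses only $|Du|\le L$, so exponential decay is the best possible under a Lipschitz budget. We make no claim of optimality under weaker budgets, and our proof does not give an explicit value of $\gamma$.

The speed of the cascade, on the other hand, can be identified. Let $\phi_t$ be the flow map of $u$, and define
\begin{equation}\label{eq:lambda}
\lambda=\lim_{n\to\infty}\frac1n\,\E\log|D\phi_n(x)^{-1}| .
\end{equation}
The limit exists and is independent of $x$; see Section \ref{sec:waves}. It is minus the smallest Lagrangian Lyapunov exponent, and equals the largest one when $d=2$.

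\begin{theorem}\label{thm:cascade}
Assume {\rm(I)}. Then $\lambda>0$, and almost surely the following hold for every $v_0\in H$ and every $\varepsilon\in(0,1)$.
\begin{enumerate}
\item If $\nu=0$, then
\[
\lim_{t\to\infty}\ \sum_{\e^{(\lambda-\varepsilon)t}\le|k|\le\e^{(\lambda+\varepsilon)t}}|\widehat v(t,k)|^2=\|v_0\|^2 .
\]
\item Let $v^\nu$ be the solution with viscosity $\nu>0$, and put $t_\nu=|\log\nu|/(2\lambda)$. Then
\[
\lim_{\nu\to0}\|v^\nu((1-\varepsilon)t_\nu)\|=\|v_0\|,\qquad
\lim_{\nu\to0}\|v^\nu((1+\varepsilon)t_\nu)\|=0 .
\]
\end{enumerate}
\end{theorem}

Finally, we add a source $f\,\dot W_t$ to the right-hand side of \eqref{eq:pv}, where $0\ne f\in H^1$ and $W$ is a standard real Brownian motion independent of $u$. Starting from $v_0=0$, we define the cumulative energy spectrum
\[
\mathcal E_\nu(N)=\lim_{n\to\infty}\E\sum_{|k|\le N}|\widehat v(n,k)|^2,\qquad N\in[1,\infty].
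\]

\begin{theorem}\label{thm:batchelor}
Assume {\rm(I)}. Let $\nu\in[0,1]$ and $N\in[1,\infty]$ be such that $K=\min\{N,\nu^{-1/2}\}$ is finite. Then $\mathcal E_\nu(N)$ exists and is finite, and
\[
\mathcal E_\nu(N)=\Big(\frac{\|f\|^2}{\lambda}+o(1)\Big)\log K\qquad\text{as }K\to\infty,
\]
uniformly in $\nu$ and $N$.
\end{theorem}

Theorems \ref{thm:cascade} and \ref{thm:batchelor} hold for a passive scalar with the same $\lambda$; see Remark \ref{rem:scalar}. For the flows \eqref{eq:u} this answers the second question of \cite{KW}: to leading order, the pressure neither accelerates nor delays the cascade.

\subsection*{Organisation of the paper}
Section \ref{sec:prelim} collects energy estimates, introduces a Markov chain that describes the mean energy spectrum, and identifies its jumps at high frequency. In Section \ref{sec:mixing} we prove a spectral gap for the averaged evolution of covariances and deduce Theorem \ref{thm:mixing} and Corollary \ref{cor:main}. Section \ref{sec:cascade} contains a large deviation estimate for the chain, from which Theorems \ref{thm:cascade} and \ref{thm:batchelor} follow.

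\section{The Fourier chain and preliminary results}\label{sec:prelim}

For $k\in\Z^d\setminus\{0\}$ let
\[
H_k=\{w\,\e^{\ii k\cdot x}:w\in\mathbb C^d,\ w\cdot k=0\},
\]
so that $H=\bigoplus_kH_k$. We denote by $\Pi_k$ the orthogonal projection onto $H_k$, and set $\Pi_{\le N}=\sum_{|k|\le N}\Pi_k$ and $\Pi_{>N}=1-\Pi_{\le N}$. We write $G(\D)$ for the Fourier multiplier with symbol $G$, and $\tau_\alpha f=f(\cdot+\alpha)$. The letters $c,C$ denote positive deterministic constants that never depend on $\nu$.

\subsection{Energy estimates}
For smooth $u$, the linear problem \eqref{eq:pv} is well posed in $H$ and propagates smoothness, as one sees by Galerkin approximation. Let $S^\nu(t,r)$ be the solution operator from time $r$ to time $t\ge r$, and let $S^\nu(t)=S^\nu(t,0)$. We have the energy identity
\begin{equation}\label{eq:energy}
\|S^\nu(t,r)f\|^2+2\nu\int_r^t\|S^\nu(\sigma,r)f\|_{H^1}^2\dd\sigma=\|f\|^2 .
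\end{equation}
The adjoint of $S^\nu(t,r)$ is the solution operator for the field $-u$ run backwards in time, and so obeys the same estimates. In particular, $S^0(t,r)$ is unitary.

\begin{lemma}\label{lem:energy}
Write $S^\nu=S^\nu(t,r)$ and $T=t-r$. Then
\begin{align}
\|S^\nu\|_{H^s\to H^s}&\le\e^{|s|LT}, &&|s|\le1,\label{eq:Hs}\\
\|S^\nu\|_{H\to H^s},\ \|S^\nu\|_{H^{-s}\to H}&\le\e^{L}\nu^{-s/2}, &&0\le s\le1,\ T=1,\ \nu>0,\label{eq:smooth}\\
\|S^\nu-S^0\|_{H^1\to H}&\le\sqrt{\nu T}\,\e^{LT},\label{eq:nu0}\\
\|S^\nu-S^{\nu'}\|_{H\to H}&\le\sinh\big(\tfrac12|\log(\nu/\nu')|\big), &&\nu,\nu'>0.\label{eq:nunu}
\end{align}
Moreover, for every $f\in H$,
\begin{equation}\label{eq:loss}
\|S^\nu f-S^0f\|^2\le(1+\e^{2LT})\big(\|f\|^2-\|S^\nu f\|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
By density we may take smooth data. Testing \eqref{eq:pv} with the divergence-free field $-\Delta v$ removes the pressure and gives $\frac{\mathrm d}{\mathrm dt}\|v\|_{H^1}^2\le2L\|v\|_{H^1}^2$. Together with \eqref{eq:energy}, duality and interpolation, this proves \eqref{eq:Hs}. It also gives
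\[
\|v(r+1)\|_{H^1}^2\le\e^{2L}\int_r^{r+1}\|v\|_{H^1}^2\le\frac{\e^{2L}}{2\nu}\|v(r)\|^2,
\]
and \eqref{eq:smooth} follows in the same way.

The other estimates come from Duhamel's formula
\begin{equation}\label{eq:duhamel}
\langle(S^{\nu'}-S^\nu)f,g\rangle=(\nu-\nu')\int_r^t\big\langle\nabla S^{\nu'}(\sigma,r)f,\nabla S^\nu(t,\sigma)^*g\big\rangle\dd\sigma .
\end{equation}
By Cauchy--Schwarz and \eqref{eq:energy}, the right-hand side is at most $|\nu-\nu'|(4\nu\nu')^{-1/2}\|f\|\|g\|$ in modulus, which is \eqref{eq:nunu}. If $\nu'=0$, we estimate the first factor by \eqref{eq:Hs} instead, and obtain \eqref{eq:nu0}.

For \eqref{eq:loss}, let $v(\sigma)=S^\nu(\sigma,r)f$ and $\delta=\|f\|^2-\|v(t)\|^2$. Two applications of \eqref{eq:Hs} give $\|S^0(t,\sigma)^*v(t)\|_{H^1}\le\e^{2LT}\|v(\sigma)\|_{H^1}$. Using \eqref{eq:duhamel} with $(\nu',\nu)$ replaced by $(\nu,0)$ and with $g=v(t)$, we find
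\[
|\langle(S^\nu-S^0)f,v(t)\rangle|\le\nu\,\e^{2LT}\int_r^t\|v\|_{H^1}^2=\tfrac12\e^{2LT}\delta .
\]
Since $\|S^\nu f-S^0f\|^2=\delta+2\operatorname{Re}\langle(S^\nu-S^0)f,v(t)\rangle$, the claim follows.
\end{proof}

\subsection{Covariances and the Fourier chain}
Let $\|\cdot\|_\HS$ be the Hilbert--Schmidt norm for operators on $H$. The $j$-th step of the first cycle has solution operator $R_j^\nu=S^\nu(\frac jm,\frac{j-1}m)$, and we define
\[
\Phi_j^\nu Q=\E\big[R^\nu_j\,Q\,(R^\nu_j)^*\big],\qquad\Phi^\nu=\Phi^\nu_m\circ\dots\circ\Phi^\nu_1 .
\]
Each $\Phi_j^\nu$ preserves self-adjointness and does not increase $\|\cdot\|_\HS$. By independence,
\begin{equation}\label{eq:cov}
\E\big[S^\nu(n)\,Q\,S^\nu(n)^*\big]=(\Phi^\nu)^nQ .
\end{equation}
Let $\e^{aX_j}$, $a\in\R$, be the unitary group that solves \eqref{eq:pv} with $u=u_j$ and $\nu=0$. On smooth fields, $X_jv$ is the Leray projection of $-(u_j\cdot\nabla)v$. If the $j$-th step has amplitude $a$ and phase $\alpha$, then
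\begin{equation}\label{eq:R0}
R_j^0=\tau_\alpha\,\e^{aX_j}\,\tau_\alpha^* .
\end{equation}

We call an operator \emph{diagonal} if it commutes with all translations, or equivalently with all $\Pi_k$. The diagonal part of $Q$ is
\[
\mathcal PQ=\sum_k\Pi_kQ\Pi_k=\int_{\T^d}\tau_\alpha Q\tau_\alpha^*\dd\alpha .
\]
Because the phases are uniform, $\tau_\alpha R^\nu_j\tau_\alpha^*$ has the same law as $R^\nu_j$. Hence $\Phi_j^\nu$ commutes with $\mathcal P$ and preserves diagonal operators. Writing $f\otimes f$ for the operator $g\mapsto\langle g,f\rangle f$, we obtain
\begin{equation}\label{eq:spectrum}
\E\|\Pi_kS^\nu(n)f\|^2=\tr\big(\Pi_k\,(\Phi^\nu)^n\,\mathcal P(f\otimes f)\big).
\end{equation}

This formula has a probabilistic interpretation. The \emph{Fourier chain} $(z_n)$ is a Markov chain with killing, whose states are the unit vectors of the spaces $H_k$. We write $k_n$ for the frequency of $z_n$. A transition from the state $z$ is made as follows.
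\begin{enumerate}
\item Sample an independent copy $S$ of $S^\nu(1)$.
\item For each $k'$, jump to $\Pi_{k'}Sz/\|\Pi_{k'}Sz\|$ with probability $\|\Pi_{k'}Sz\|^2$.
\item With the remaining probability $1-\|Sz\|^2$, the chain is killed.
\end{enumerate}
This is the trajectory construction for open quantum random walks \cite{APSS}. For scalars with white-in-time advection, a closed equation for the mean spectrum was used in \cite{LTZ}.

Throughout, events and expectations that involve $z_n$ or $k_n$ are restricted to survival up to time $n$. For a state $z$ the operator $z\otimes z$ is diagonal, so
\[
\E_z[z_1\otimes z_1]=\mathcal P\Phi^\nu(z\otimes z)=\Phi^\nu(z\otimes z).
\]
Given $\|v_0\|=1$, start the chain at $\Pi_kv_0/\|\Pi_kv_0\|$ with probability $\|\Pi_kv_0\|^2$. By induction $\E[z_n\otimes z_n]=(\Phi^\nu)^n\mathcal P(v_0\otimes v_0)$, and \eqref{eq:spectrum} becomes
\begin{equation}\label{eq:chain}
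\Prob[k_n=k]=\E\|\Pi_kS^\nu(n)v_0\|^2 .
\end{equation}

\subsection{Plane waves and Lyapunov exponents}\label{sec:waves}
At high frequency the pressure rotates the polarisation of a wave, but to leading order it changes neither its energy density nor its wave vector. We make this precise with a geometric optics ansatz of the kind used in hydrodynamic stability \cite{FV,LH}.

\begin{lemma}\label{lem:wave}
Let $u$ be any smooth divergence-free field on $[0,T]\times\T^d$. Let $\phi_t$ be its flow, let $M(x)=D\phi_T(x)^{-\top}$, and let $S$ be the inviscid solution operator from time $0$ to time $T$. Let $g\in C(\T^d)$, and let $G\in C^\infty(\R^d\setminus\{0\})$ be bounded. Then, for every $k$ and every unit vector $z\in H_k$,
\[
\Big|\big\langle g\,G(\D/|k|)Sz,Sz\big\rangle-\int_{\T^d}g(\phi_T(x))\,G\Big(\frac{M(x)k}{|k|}\Big)\dd x\Big|\le C|k|^{-1/2},
\]
where $C$ depends only on $d$, $T$, $g$, $G$ and a bound for $\sup_t\|u(t)\|_{C^3}$.
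\end{lemma}

\begin{proof}
Write $z=w\,\e^{\ii k\cdot x}$ and $D_t=\partial_t+u\cdot\nabla$. Lifting the flow to $\R^d$, set $\theta=k\cdot\phi_t^{-1}(x)$ and $\xi=\nabla\theta/|k|$. Both $\e^{\ii\theta}$ and $\xi$ are periodic, and
\[
D_t\theta=0,\qquad D_t\xi=-Du^\top\xi,\qquad\xi(T,\phi_T(x))=M(x)k/|k| .
\]
In particular, $\xi$ stays in a fixed compact subset of $\R^d\setminus\{0\}$. Define $b$ by the linear transport problem
\[
D_tb=\mu\,\xi,\qquad\mu=\frac{\xi\cdot(Du\,b)}{|\xi|^2},\qquad b(0)=w .
\]
Then $D_t(\xi\cdot b)=0$, so $\xi\cdot b\equiv0$. As $\xi$ is real, it follows that $D_t|b|^2=0$, so $|b|\equiv1$. The functions $\xi$, $b$ and $\mu$ are bounded in $C^1_x$, uniformly in $k$ and $w$.

Let $y=b\,\e^{\ii\theta}$ and $\tilde p=\ii\mu\,\e^{\ii\theta}/|k|$. Then
\[
D_ty+\nabla\tilde p=O(|k|^{-1}),\qquad\|\nabla\tilde p\|\le C,\qquad\nabla\cdot y=\e^{\ii\theta}\,\nabla\cdot b .
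\]
Let $(v,p)$ be the exact solution with datum $z$. Since $-\Delta p=\nabla\cdot((u\cdot\nabla)v)=\nabla\cdot((v\cdot\nabla)u)$, we also have $\|\nabla p\|\le C$. If $\varpi$ is the mean-free part of $p-\tilde p$, then
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|v-y\|^2=\operatorname{Re}\langle\nabla\varpi,y\rangle+O(|k|^{-1})=-\operatorname{Re}\langle\varpi,\e^{\ii\theta}\,\nabla\cdot b\rangle+O(|k|^{-1}).
\]
The $C^3$ bound on $u$ also bounds $b$ in $C^2_x$. We may therefore insert $\e^{\ii\theta}=\xi\cdot\nabla\e^{\ii\theta}/(\ii|k||\xi|^2)$ and integrate by parts, which shows that the last pairing is at most $C\|\nabla\varpi\|/|k|$. Hence
\begin{equation}\label{eq:wkb}
\|Sz-y(T)\|\le C|k|^{-1/2}.
\end{equation}

We now work at time $T$. By Taylor's formula, for $h\in\R^d$,
\[
y(x+h/|k|)=\e^{\ii h\cdot\xi(x)}y(x)+O\big((|h|+|h|^2)/|k|\big).
\]
Fourier inversion then gives $G_0(\D/|k|)y=G_0(\xi)y+O(|k|^{-1})$ for each $G_0\in C_c^\infty(\R^d)$. Choose $\psi\in C_c^\infty(\R^d\setminus\{0\})$ equal to one on the compact set above, and put $G(0)=0$. Taking $G_0=\psi$ and $G_0=G\psi$, we find in $L^2$ that
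\[
G(\D/|k|)y=(G\psi)(\D/|k|)y+O(|k|^{-1})=G(\xi)y+O(|k|^{-1}).
\]
Since $|y|\equiv1$, this and \eqref{eq:wkb} show that the pairing in the statement equals $\int g\,G(\xi)\dd x+O(|k|^{-1/2})$. The volume-preserving change of variables $\phi_T$ completes the proof.
\end{proof}

We return to the random field \eqref{eq:u}. Let $F_n$ be the flow map from time $n-1$ to time $n$. For fixed $x$,
\[
D\phi_n(x)^{-\top}=M_n\cdots M_1,\qquad M_n=DF_n(\phi_{n-1}(x))^{-\top}.
\]
The map $F_n$ is independent of the earlier cycles, and the law of $DF_n(x')$ does not depend on $x'$. Thus the $M_n$ are bounded, independent and identically distributed matrices in $SL_d(\R)$, with a law that does not depend on $x$. By subadditivity the limit \eqref{eq:lambda} exists, and $0\le\lambda\le L$. We use the following classical result; see \cite{FK} and \cite[Part A, Chapter III]{BL}.

\begin{proposition}\label{prop:FK}
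Let $M_1,M_2,\dots$ be independent matrices with a common, compactly supported law on $SL_d(\R)$, and let $\lambda=\lim n^{-1}\E\log|M_n\cdots M_1|$. If no nonzero proper subspace is invariant under every matrix in the support, then $n^{-1}\E\log|M_n\cdots M_1\eta|\to\lambda$ uniformly over unit vectors $\eta\in\R^d$.
\end{proposition}

Condition (I) implies the hypothesis of this proposition. Indeed, setting all amplitudes but one to zero, we see that the support contains the inverse transpose Jacobian of the time-$a$ flow of $u_j$, at every point and for every $|a|\le A$. Its derivative at $a=0$ is $-Du_j(x)^\top$.

\section{Almost-sure mixing for all viscosities: proof of Theorem \ref{thm:mixing}}\label{sec:mixing}

The main step is to show that one cycle of the flow strictly contracts diagonal covariances.

\begin{proposition}[Spectral gap]\label{prop:gap}
Assume {\rm(S)}. There is $\rho\in(0,1)$ such that $\|\Phi^\nu Q\|_\HS\le\rho\|Q\|_\HS$ for all $\nu\in[0,1]$ and all self-adjoint diagonal Hilbert--Schmidt operators $Q$.
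\end{proposition}

We argue by contradiction, in three stages.
\begin{itemize}
\item If the gap fails, some sequence of covariances almost commutes with every inviscid group $\e^{aX_j}$.
\item Such a sequence cannot keep any mass at bounded frequencies.
\item Nor can it escape to infinity, because it would leave behind a measure on wave directions that is invariant under too many shears.
\end{itemize}
The passage from almost invariant Hilbert--Schmidt operators to almost invariant states is taken from the theory of amenable representations \cite{Bekka}. The obstruction in the last stage is the one in Furstenberg's criterion \cite{Furstenberg}, and its use to prove a spectral gap follows Burger's argument for relative property (T) \cite{Burger}.

\subsection{Almost invariant covariances}
We call a sequence $(Q_i)$ of self-adjoint diagonal operators with $\|Q_i\|_\HS=1$ \emph{almost invariant} if
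\begin{equation}\label{eq:ai}
\lim_{i\to\infty}\|\e^{aX_j}Q_i\,\e^{-aX_j}-Q_i\|_\HS=0\qquad\text{for all }a\in\R
\end{equation}
holds for every $j$. The next lemma removes the viscosity from the problem.

\begin{lemma}\label{lem:ai}
Let $Q_i$ be self-adjoint and diagonal with $\|Q_i\|_\HS=1$, and let $\nu_i\in[0,1]$. If $\|\Phi_j^{\nu_i}Q_i\|_\HS\to1$ for some $j$, then \eqref{eq:ai} holds for this $j$, and $\|\Phi_j^{\nu_i}Q_i-Q_i\|_\HS\to0$.
\end{lemma}

\begin{proof}
We drop the indices and write $Q'=\Phi^\nu_jQ$ and $\delta=1-\|Q'\|_\HS^2\to0$. Since $Q'$ is the mean of $R^\nu Q(R^\nu)^*$ and $R^\nu$ is a contraction,
\[
\E\|R^\nu Q(R^\nu)^*-Q'\|_\HS^2\le\delta,\qquad\E\|R^\nu Q\|_\HS^2\ge1-\delta .
\]
Apply \eqref{eq:loss} to the images under $Q$ of an orthonormal basis and sum. This gives $\E\|(R^\nu-R^0)Q\|_\HS^2\le C\delta$. As $Q$ is self-adjoint,
\[
\|R^\nu Q(R^\nu)^*-R^0Q(R^0)^*\|_\HS\le2\|(R^\nu-R^0)Q\|_\HS,
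\]
and therefore $\E\|R^0Q(R^0)^*-Q'\|_\HS\le C\sqrt\delta$. Both $Q$ and $Q'$ commute with translations. By \eqref{eq:R0}, the function $g(a)=\|\e^{aX}Q\e^{-aX}-Q'\|_\HS$ thus satisfies $\int_{-A}^Ag\le C\sqrt\delta$.

Put $h(a)=\|\e^{aX}Q\e^{-aX}-Q\|_\HS$. By unitarity, $h(a)\le g(a+a')+g(a')$ for all $a,a'$. If $|a|\le A$, we average over an interval of $a'$ of length $A$ on which both $a'$ and $a+a'$ lie in $[-A,A]$, and obtain $h(a)\le C\sqrt\delta$. Since $h$ is subadditive, \eqref{eq:ai} follows. Finally, $\|Q'-Q\|_\HS\le g(a)+h(a)$, and we average over $a\in[-A,A]$.
\end{proof}

\subsection{Low frequencies}

\begin{lemma}\label{lem:low}
Assume {\rm(S)}, and let $(Q_i)$ be almost invariant. Then $\|\Pi_kQ_i\|_\HS\to0$ for every $k$.
\end{lemma}

\begin{proof}
The $Q_i$ are diagonal and each $H_k$ has finite dimension. It is therefore enough to show that every weak limit point $Q$ of the sequence, in the Hilbert--Schmidt class, vanishes. Such a $Q$ is compact, self-adjoint and diagonal, and it commutes with all $\e^{aX_j}$.

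Suppose that $Q\ne0$, and let $V$ be the eigenspace of a nonzero eigenvalue. It has finite dimension and is the direct sum of the spaces $V_k=V\cap H_k$, so it consists of trigonometric polynomials. It is invariant under $\e^{aX_j}$, hence under $X_j$. Consequently $\Pi_{k+l}X_j$ maps $V_k$ into $V_{k+l}$. Explicitly,
\begin{equation}\label{eq:triad}
\Pi_{k+l}X_j(w\,\e^{\ii k\cdot x})=-\ii\,(\widehat u_j(l)\cdot k)\,(P_{k+l}w)\,\e^{\ii(k+l)\cdot x},
\end{equation}
where $P_{k'}$ is the orthogonal projection of $\mathbb C^d$ with kernel $\mathbb Ck'$.

Pick $k$ with $V_k\ne\{0\}$. By (S) there are $j$ and $l$ with $\widehat u_j(l)\cdot k\ne0$, and $l\ne0$ because $u_j$ is mean-free. Since $u_j$ is real, we may replace $l$ by $-l$ and assume $k\cdot l\ge0$. Consider the frequencies $k^{(n)}=k+nl$, $n\ge0$. Incompressibility gives $\widehat u_j(l)\cdot k^{(n)}=\widehat u_j(l)\cdot k\ne0$. Moreover $k^{(n)}\cdot k^{(n+1)}>0$, so $P_{k^{(n+1)}}$ is injective on the orthogonal complement of $k^{(n)}$. By \eqref{eq:triad}, $V_{k^{(n)}}\ne\{0\}$ for every $n$, which contradicts $\dim V<\infty$.
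\end{proof}

\subsection{High frequencies}

\begin{lemma}\label{lem:high}
Under {\rm(S)} there is no almost invariant sequence.
\end{lemma}

\begin{proof}
Suppose that $(Q_i)$ is almost invariant. The operators $Q_i^2$ are nonnegative and diagonal, with trace one. The trace norm of a product is at most the product of the Hilbert--Schmidt norms, so \eqref{eq:ai} implies
\begin{equation}\label{eq:trace}
\e^{aX_j}Q_i^2\,\e^{-aX_j}-Q_i^2\longrightarrow0\qquad\text{in trace norm}.
\end{equation}
Let $m_i(k)=\tr(\Pi_kQ_i^2)$. Along a subsequence, the probability measures $\sum_km_i(k)\delta_{k/|k|}$ converge weakly to a probability measure $\sigma$ on the unit sphere. By Lemma \ref{lem:low}, $\sum_km_i(k)|k|^{-1/2}\to0$.

Let $g\in C(\T^d)$, and let $F$ be real, smooth and homogeneous of degree zero on $\R^d\setminus\{0\}$. Fix $j$, let $\varphi_a$ be the time-$a$ flow of $u_j$, and put $M_a=D\varphi_a^{-\top}$. We test \eqref{eq:trace} against the compression to $H$ of the bounded operator $gF(\D)$. Each $Q_i^2$ is a countable convex combination of projections $z\otimes z$ with $z\in H_k$, and the total weight at frequency $k$ is $m_i(k)$. Applying Lemma \ref{lem:wave} to each $z$ and passing to the limit, we obtain
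\[
\int_{\T^d}g(\varphi_a(x))\int F(M_a(x)\eta)\dd\sigma(\eta)\dd x=\int_{\T^d}g\dd x\int F\dd\sigma .
\]
Here $g$ is arbitrary and $\varphi_a$ preserves volume. By continuity in $x$, it follows that
\[
\int F(M_a(x)\eta)\dd\sigma(\eta)=\int F\dd\sigma\qquad\text{for all }x\in\T^d,\ a\in\R .
\]
Differentiation at $a=0$ gives $\int\nabla F(\eta)\cdot Du_j(x)^\top\eta\dd\sigma(\eta)=0$. We take the Fourier coefficient at $l\ne0$ and separate real and imaginary parts. For $\zeta=\operatorname{Re}\widehat u_j(l)$ and for $\zeta=\operatorname{Im}\widehat u_j(l)$, this yields
\begin{equation}\label{eq:inf}
\int(\zeta\cdot\eta)\;l\cdot\nabla F(\eta)\dd\sigma(\eta)=0 .
\end{equation}

Consider the shears $\Gamma_t\eta=\eta+t(\zeta\cdot\eta)l$. Since $\zeta\cdot l=0$, they are invertible, fix $l$, and preserve $\zeta\cdot\eta$. Identity \eqref{eq:inf}, applied to $F\circ\Gamma_t$, says that $\int F(\Gamma_t\eta)\dd\sigma$ has zero derivative in $t$. We choose $F(\eta)=(\zeta\cdot\eta)^2/|\eta|^2$ and let $t\to\infty$. By dominated convergence,
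\[
\int(\zeta\cdot\eta)^2\dd\sigma(\eta)=\lim_{t\to\infty}\int\frac{(\zeta\cdot\eta)^2}{|\eta+t(\zeta\cdot\eta)l|^2}\dd\sigma(\eta)=0 .
\]
Thus $\sigma$-almost every unit vector $\eta$ is orthogonal to all Fourier coefficients of all the $u_j$. This contradicts (S).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
If the claim is false, there are $\nu_i\in[0,1]$ and self-adjoint diagonal $Q_i$ of norm one with $\|\Phi^{\nu_i}_m\cdots\Phi^{\nu_i}_1Q_i\|_\HS\to1$. Then $\|\Phi^{\nu_i}_1Q_i\|_\HS\to1$. By Lemma \ref{lem:ai}, \eqref{eq:ai} holds for $j=1$, and $\|\Phi^{\nu_i}_m\cdots\Phi^{\nu_i}_2Q_i\|_\HS\to1$. Repeating the argument for $j=2,\dots,m$, we find that $(Q_i)$ is almost invariant, contrary to Lemma \ref{lem:high}.
\end{proof}

\subsection{From the spectral gap to almost-sure estimates}
We first record a consequence for data that are merely square integrable. We have $\|\Pi_{\le N}\|_\HS\le CN^{d/2}$ and $\|\mathcal P(v_0\otimes v_0)\|_\HS\le\|v_0\|^2$. Hence \eqref{eq:spectrum} and Proposition \ref{prop:gap} give
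\begin{equation}\label{eq:escape}
\E\|\Pi_{\le N}S^\nu(n)v_0\|^2\le CN^{d/2}\rho^n\|v_0\|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
Assume (S). Put $Y_n(\nu)=\|S^\nu(n)\|_{H^d\to H^{-d}}\le1$ and $Q=|\D|^{-2d}$, which is diagonal and Hilbert--Schmidt. By \eqref{eq:cov} and Proposition \ref{prop:gap},
\[
\E\,Y_n(\nu)^2\le\E\big\||\D|^{-d}S^\nu(n)|\D|^{-d}\big\|_\HS^2=\tr\big(Q\,(\Phi^\nu)^nQ\big)\le C\rho^n .
\]

Next we bound $Y_n^*=\sup_{\nu\in[0,1]}Y_n(\nu)$. It is measurable, because $Y_n$ is continuous in $\nu$ by \eqref{eq:nu0} and \eqref{eq:nunu}. For $n\ge1$ let $\delta=\rho^{n/4}$ and $\nu_*=\delta^2\e^{-2Ln}/n$, and set
\[
\mathcal N=\{0\}\cup\big(\{\e^{-i\delta}:i=0,1,2,\dots\}\cap[\nu_*,1]\big).
\]
This set has at most $Cn/\delta$ elements. If $\nu\le\nu_*$, then $Y_n(\nu)\le Y_n(0)+\delta$ by \eqref{eq:nu0}. If $\nu>\nu_*$, some positive $\nu'\in\mathcal N$ has $|\log(\nu/\nu')|\le\delta$, and $Y_n(\nu)\le Y_n(\nu')+\delta$ by \eqref{eq:nunu}. Therefore
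\begin{equation}\label{eq:sup}
\E\,(Y_n^*)^2\le2\delta^2+Cn\,\delta^{-1}\rho^n\le C\rho^{n/2}.
\end{equation}

It suffices to prove \eqref{eq:mixing} for $s\le1$, since the norms increase with $s$. By interpolation with $\|S^\nu(n)\|_{H\to H}\le1$ and by \eqref{eq:Hs},
\[
\|S^\nu(t)\|_{H^s\to H^{-s}}\le\e^L(Y_n^*)^{s/d}\qquad\text{for }t\in[n,n+1].
\]
So \eqref{eq:mixing} holds with $C_\omega=\e^{L+\gamma}\sup_{n\ge0}\e^{\gamma n}(Y_n^*)^{s/d}$. Let $\kappa=\min\{1,qs/(2d)\}$. Using $Y_n^*\le1$, Jensen's inequality and \eqref{eq:sup}, we get
\[
\E\,C_\omega^q\le C\sum_{n\ge0}\e^{q\gamma n}\rho^{\kappa n/2},
\]
which is finite when $\gamma$ is small.

Now suppose that (S) fails. Then $\xi\cdot u\equiv0$ for some fixed $\xi\ne0$, which we normalise to have one coordinate equal to $1$. By Dirichlet's approximation theorem, for each integer $J\ge1$ there are an integer $1\le n\le J^{d-1}$ and $k\in\Z^d\setminus\{0\}$ with $|k-n\xi|\le C/J$. Thus $|k|\le CJ^{d-1}$ and $|k\cdot u|\le C/J$. For a unit vector $z\in H_k$ we have $(u\cdot\nabla)z=\ii(k\cdot u)z$, so Duhamel's formula gives $\|S^0(t)z-z\|\le Ct/J$. This is at most $\frac12$ for some $J\le C(1+t)$. For that choice,
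\[
\|S^0(t)z\|_{H^{-s}}\ge\tfrac12|k|^{-s}=\tfrac12|k|^{-2s}\|z\|_{H^s}\ge c\,(1+t)^{-2s(d-1)}\|z\|_{H^s}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $\nu=0$. The first bound follows from \eqref{eq:mixing} and $\|v_0\|^2=\|v(t)\|^2\le\|v(t)\|_{H^s}\|v(t)\|_{H^{-s}}$. The second is \eqref{eq:Hs} for $S^0(t)^{-1}=S^0(t)^*$.

Let $\nu>0$. For $t\ge2$ write $S^\nu(t)=S^\nu(t,t-1)\,S^\nu(t-1,1)\,S^\nu(1,0)$. The field $u(1+\cdot)$ has the same law as $u$, so Theorem \ref{thm:mixing} bounds the middle factor from $H^s$ to $H^{-s}$. By \eqref{eq:smooth}, the outer factors together cost $\e^{2L}\nu^{-s}$. For $t\le2$ we use \eqref{eq:energy}.
\end{proof}

\section{The energy cascade: proof of Theorems \ref{thm:cascade} and \ref{thm:batchelor}}\label{sec:cascade}

In this section we assume (I). By \eqref{eq:escape}, the Fourier chain soon leaves any bounded set of frequencies for good. From then on, Lemma \ref{lem:wave} says that $k_n$ moves like a vector multiplied by the random matrices $M_n$, until viscosity kills the chain. This leads to the following estimate.

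\begin{proposition}\label{prop:ld}
For every $\varepsilon>0$ there are $c,C>0$ such that, for all $\nu\in[0,1]$, $n\ge0$ and $v_0\in H^1$,
\[
\E\sum_{|\log|k|-\lambda n|>\varepsilon n}\|\Pi_kS^\nu(n)v_0\|^2\le C\e^{-cn}\|v_0\|_{H^1}^2 .
\]
Moreover, $\lambda>0$.
\end{proposition}

\begin{proof}
We may assume $\varepsilon\le1$ and $\|v_0\|=1$. By \eqref{eq:chain}, the left-hand side is $\Prob[\,|\log|k_n|-\lambda n|>\varepsilon n\,]$. Let $\delta=\varepsilon/(L+6)$. By Proposition \ref{prop:FK} we can fix an integer $T\ge1$ such that
\begin{equation}\label{eq:T}
\big|\E\log|M_T\cdots M_1\eta|-\lambda T\big|\le\delta T\qquad\text{whenever }|\eta|=1 .
\end{equation}

\emph{Step 1: one block.} Start the chain from $z\in H_k$ and put $Z=\log(|k_T|/|k|)-\lambda T$. We claim that there are $N\ge1$ and $\beta>0$, independent of $\nu$, such that
\begin{equation}\label{eq:drift}
\E_z\,\e^{\pm\beta Z}\le\e^{3\beta\delta T}\qquad\text{whenever }|k|>N .
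\end{equation}
By \eqref{eq:chain} and \eqref{eq:Hs} with $s=\pm1$, we have $\E_z\,\e^{2|Z|}\le2\e^{4LT}$. In particular $\E_zZ^2\le C$, and for $\beta\le1$,
\begin{equation}\label{eq:taylor}
\E_z\,\e^{\pm\beta Z}\le\Prob_z[\text{survival up to }T]+\beta|\E_zZ|+C\beta^2 .
\end{equation}

Suppose first that $\nu=0$. Let $\psi\in C_c^\infty(\R^d\setminus\{0\};[0,1])$ equal one on $\{\e^{-LT}\le|\xi|\le\e^{LT}\}$. We apply Lemma \ref{lem:wave} with $g=1$ and with $G=\psi\log|\cdot|$ and $G=1-\psi$, and average over $u$. This gives
\[
\E_z\big[(\psi\log|\cdot|)(k_T/|k|)\big]=\E\log\frac{|M_T\cdots M_1k|}{|k|}+O(|k|^{-1/2}),
\qquad
\E_z\big[(1-\psi)(k_T/|k|)\big]=O(|k|^{-1/2}).
\]
By Cauchy--Schwarz and \eqref{eq:T}, it follows that $|\E_zZ|\le\delta T+C|k|^{-1/4}$.

For general $\nu$, estimate \eqref{eq:nu0} shows that the laws of $k_T$ with and without viscosity differ by at most $C\sqrt\nu\,|k|$ in $\ell^1$. Another application of Cauchy--Schwarz yields
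\[
|\E_zZ|\le\delta T+C|k|^{-1/4}+C(\nu|k|^2)^{1/4}.
\]
We fix $N$ and $\kappa>0$ so that the right-hand side is at most $2\delta T$ when $|k|>N$ and $\nu|k|^2\le\kappa$. In this range \eqref{eq:taylor} gives \eqref{eq:drift} for all small $\beta$.

It remains to treat $\nu|k|^2>\kappa$. Let $v(t)=S^\nu(t)z$ and $\ell=1-\|v(1)\|^2$. For $t\le1$, by \eqref{eq:Hs},
\[
1-\ell\le\|v(t)\|^2\le\|v(t)\|_{H^{-1}}\|v(t)\|_{H^1}\le\e^L|k|^{-1}\|v(t)\|_{H^1}.
\]
The energy identity then gives $\ell\ge2\kappa\,\e^{-2L}(1-\ell)^2$, so $\ell\ge c_0$ for a deterministic $c_0>0$. The right-hand side of \eqref{eq:taylor} is now at most $1-c_0+C\beta$, which is less than one for small $\beta$. This proves \eqref{eq:drift}.

\emph{Step 2: many blocks.} We may assume that $n$ is large. Choose an integer $n_1\in[\delta n,\delta n+T)$ such that $T$ divides $n-n_1$. Let $\mathcal A$ be the event that the chain survives up to time $n$ and $|k_i|>N$ for $n_1\le i\le n$. By \eqref{eq:chain} and \eqref{eq:escape}, the probability that the chain survives but $\mathcal A$ fails is at most $C\rho^{\delta n}$.

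Let $\Sigma=\log(|k_n|/|k_{n_1}|)-\lambda(n-n_1)$. The Markov property and \eqref{eq:drift} give $\E[\e^{\pm\beta\Sigma}\mathbf 1_{\mathcal A}]\le\e^{3\beta\delta n}$. Hence
\[
\Prob\big[\mathcal A\cap\{|\Sigma|>4\delta n\}\big]\le2\e^{-\beta\delta n}.
\]
Also, by \eqref{eq:Hs} and Chebyshev's inequality,
\[
\Prob\big[\log|k_{n_1}|>(L+1)n_1\big]\le\e^{-2n_1}\|v_0\|_{H^1}^2 .
\]
Outside these three events, a surviving chain satisfies $|\log|k_n|-\lambda n|\le4\delta n+(L+1)n_1\le\varepsilon n$. This proves the estimate.

\emph{Step 3: positivity.} Suppose that $\lambda=0$, and take $\nu=0$. The estimate just proved gives $\E\|\Pi_{\le\e^{\varepsilon n}}S^0(n)v_0\|^2\to1$ for every $\varepsilon>0$. This contradicts \eqref{eq:escape} as soon as $\e^{d\varepsilon/2}\rho<1$.
\end{proof}

We can now tell when the energy leaves the modes $|k|\le N$, either by moving beyond them or by being dissipated.

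\begin{corollary}\label{cor:exit}
For every $\varepsilon\in(0,1)$ there are $c,C>0$ with the following property. Let $\nu\in[0,1]$ and $N\in[1,\infty]$, with $K=\min\{N,\nu^{-1/2}\}<\infty$, and let $v_0\in H^1$. Then
\begin{align}
\E\|\Pi_{\le N}S^\nu(n)v_0\|^2&\ge\|v_0\|^2-CK^{-c}\|v_0\|_{H^1}^2 &&\text{if }\lambda n\le(1-\varepsilon)\log K,\label{eq:before}\\
\E\|\Pi_{\le N}S^\nu(n)v_0\|^2&\le C\e^{-cn}\|v_0\|_{H^1}^2 &&\text{if }\lambda n\ge(1+\varepsilon)\log K.\label{eq:after}
\end{align}
\end{corollary}

\begin{proof}
Normalise $\|v_0\|_{H^1}=1$ and write $v(t)=S^\nu(t)v_0$.

For \eqref{eq:after} we may assume $n\ge1$. Fix $\lambda'\in(\lambda/(1+\varepsilon),\lambda)$, so that $K\e^{-\lambda'n}\le\e^{-cn}$. By Proposition \ref{prop:ld}, the mean energy of $v(n)$ in the modes $|k|\le\e^{\lambda'n}$ is at most $C\e^{-cn}$. If $K=N$, these modes include all $|k|\le N$. If $K=\nu^{-1/2}$, then \eqref{eq:smooth} bounds the energy in the remaining modes by $\e^{2L}K^2\e^{-2\lambda'n}$.

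For \eqref{eq:before}, set $K'=K^{1-\varepsilon/2}$. We first show that
\begin{equation}\label{eq:tail}
\E\|\Pi_{>K'}v(i)\|^2\le CK^{-c}\qquad\text{for }0\le i\le n .
\end{equation}
If $Li\le\frac14\log K$, then \eqref{eq:Hs} bounds the left-hand side by $\e^{2Li}(K')^{-2}\le K^{-1/2}$. Otherwise we use $\log K'\ge\frac{1-\varepsilon/2}{1-\varepsilon}\lambda i$, and Proposition \ref{prop:ld} gives the bound $C\e^{-ci}\le CK^{-c/(4L)}$.

Since $S^0(i+1,i)$ is unitary and $\|v(i)\|\le1$, estimate \eqref{eq:nu0} shows that
\[
\|v(i)\|^2-\|v(i+1)\|^2\le2\big\|(S^\nu-S^0)(i+1,i)\,v(i)\big\|\le2\e^L\sqrt\nu\,K'+4\|\Pi_{>K'}v(i)\| .
\]
Here $\sqrt\nu\,K'\le K^{-\varepsilon/2}$. We take expectations and sum over $i<n\le\lambda^{-1}\log K$. By \eqref{eq:tail}, and after decreasing $c$, we get $\E\|v(n)\|^2\ge\|v_0\|^2-CK^{-c}$. As $N\ge K'$, one more use of \eqref{eq:tail} gives \eqref{eq:before}.
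\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cascade}]
The solution operators are contractions on $H$. It therefore suffices to prove both statements almost surely for a fixed $v_0\in H^1$ and a fixed $\varepsilon$, and then to intersect over countable dense sets.

Let $\nu=0$. The bound in Proposition \ref{prop:ld} is summable in $n$. So almost surely $\|v(n)-f_n\|\to0$, where $f_n$ is the part of $v(n)$ with $|\log|k|-\lambda n|\le\varepsilon n/2$. For $t\in[n,n+1]$, estimate \eqref{eq:Hs} with $s=\pm1$ shows that $S^0(t,n)f_n$ has energy at most $C\e^{-\varepsilon n}\|v_0\|^2$ outside the modes $|\log|k|-\lambda t|\le\varepsilon t$. This proves (1).

For (2), let $\nu_i=\e^{-\sqrt i}$ and
\[
n_i^-=\lfloor(1-\varepsilon/2)\,t_{\nu_i}\rfloor,\qquad n_i^+=\lceil(1+\varepsilon/2)\,t_{\nu_i}\rceil .
\]
We apply Corollary \ref{cor:exit} with $N=\infty$, so that $\log K=\lambda t_{\nu_i}=\sqrt i/2$. The nonnegative random variables
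\[
\|v_0\|^2-\|v^{\nu_i}(n_i^-)\|^2\qquad\text{and}\qquad\|v^{\nu_i}(n_i^+)\|^2
\]
then have expectation at most $C\e^{-c\sqrt i}\|v_0\|_{H^1}^2$. This is summable, so both tend to zero almost surely. Uniformly over $\nu\in[\nu_{i+1},\nu_i]$ we have $t_\nu/t_{\nu_i}\to1$, and $\sup_t\|v^\nu(t)-v^{\nu_i}(t)\|\to0$ by \eqref{eq:nunu}. Since the energy is nonincreasing in time, (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:batchelor}]
The forced solution is $v(t)=\int_0^tS^\nu(t,r)f\dd W_r$. The law of $u$ is invariant under integer time shifts, so It\^o's isometry gives
\[
\E\|\Pi_{\le N}v(n)\|^2=\sum_{i=0}^{n-1}I_i,\qquad I_i=\int_0^1\E\big\|\Pi_{\le N}S^\nu(i+1,1)f_r\big\|^2\dd r,\qquad f_r=S^\nu(1,r)f .
\]
Thus $\mathcal E_\nu(N)=\sum_{i\ge0}I_i$, with $0\le I_i\le\|f\|^2$. The field $f_r$ is independent of $S^\nu(i+1,1)$, which has the law of $S^\nu(i)$. By \eqref{eq:Hs} and \eqref{eq:energy}, with constants now depending on $f$,
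\[
\|f_r\|_{H^1}\le C,\qquad\|f_r\|^2\ge\|f\|^2-C\nu\ge\|f\|^2-CK^{-2}.
\]

Fix $\varepsilon\in(0,1)$ and apply Corollary \ref{cor:exit} conditionally on $f_r$. We obtain $I_i\ge\|f\|^2-CK^{-c}$ when $\lambda i\le(1-\varepsilon)\log K$, and $I_i\le C\e^{-ci}$ when $\lambda i\ge(1+\varepsilon)\log K$. So the series converges, and for large $K$,
\[
(1-\varepsilon)\big(\|f\|^2-CK^{-c}\big)\frac{\log K}\lambda\le\mathcal E_\nu(N)\le(1+\varepsilon)\|f\|^2\,\frac{\log K}\lambda+C .
\]
The constants do not depend on $\nu$ or $N$. We divide by $\log K$, let $K\to\infty$, and then let $\varepsilon\to0$.
\end{proof}

\begin{remark}\label{rem:scalar}
All the arguments apply to the advection-diffusion equation, with $H$ the space of mean-free scalars and $H_k=\mathbb C\,\e^{\ii k\cdot x}$. The projection $P_{k+l}$ is then absent from \eqref{eq:triad}, and in Lemma \ref{lem:wave} the wave $\e^{\ii\theta}$ is an exact solution. The exponent \eqref{eq:lambda} depends only on the flow of $u$. Hence scalars and vectors have the same cascade speed, the same leading-order dissipation time, and the same Batchelor constant. We do not claim that the best rates $\gamma$ in \eqref{eq:mixing} agree.
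\end{remark}

\begin{thebibliography}{99}

\bibitem{AAR} L.~Ts. Adzhemyan, N.~V. Antonov and A.~V. Runov, \emph{Anomalous scaling, nonlocality, and anisotropy in a model of the passively advected vector field}, Phys. Rev. E \textbf{64} (2001), 046310.

\bibitem{Agresti} A. Agresti, \emph{On anomalous dissipation induced by transport noise}, arXiv:2405.03525.

\bibitem{ACF} A. Agresti, W. Cooperman and P. Flynn, \emph{Stability of negative-regularity mixing and applications to stochastic fluids}, arXiv:2611.03519.

\bibitem{AFOG} T.~M. Antonsen, Z. Fan, E. Ott and E. Garcia-Lopez, \emph{The role of chaotic orbits in the determination of power spectra of passive scalars}, Phys. Fluids \textbf{8} (1996).

\bibitem{AP} I. Arad and I. Procaccia, \emph{Spectrum of anisotropic exponents in hydrodynamic systems with pressure}, Phys. Rev. E \textbf{63} (2001), 056302.

\bibitem{APSS} S. Attal, F. Petruccione, C. Sabot and I. Sinayskiy, \emph{Open quantum random walks}, J. Stat. Phys. \textbf{147} (2012).

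\bibitem{Batchelor} G.~K. Batchelor, \emph{Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1}, J. Fluid Mech. \textbf{5} (1959).

\bibitem{BBPS2} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, \emph{Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes}, Probab. Theory Related Fields \textbf{179} (2021).

\bibitem{BBPS1} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, \emph{Almost-sure exponential mixing of passive scalars by the stochastic Navier--Stokes equations}, Ann. Probab. \textbf{50} (2022).

\bibitem{BBPS3} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, \emph{The Batchelor spectrum of passive scalar turbulence in stochastic fluid mechanics at fixed Reynolds number}, Comm. Pure Appl. Math. \textbf{75} (2022).

\bibitem{BFPS} J. Bedrossian, P. Flynn and S. Punshon-Smith, \emph{Negative regularity mixing for random volume preserving diffeomorphisms}, arXiv:2410.19251.

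\bibitem{Bekka} M.~E.~B. Bekka, \emph{Amenable unitary representations of locally compact groups}, Invent. Math. \textbf{100} (1990).

\bibitem{BCZG} A. Blumenthal, M. Coti Zelati and R.~S. Gvalani, \emph{Exponential mixing for random dynamical systems and an example of Pierrehumbert}, Ann. Probab. \textbf{51} (2023).

\bibitem{BL} P. Bougerol and J. Lacroix, \emph{Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, 1985.

\bibitem{Burger} M. Burger, \emph{Kazhdan constants for $SL(3,\Z)$}, J. Reine Angew. Math. \textbf{413} (1991).

\bibitem{CIS} W. Cooperman, G. Iyer and S. Son, \emph{A Harris theorem for enhanced dissipation, and an example of Pierrehumbert}, Nonlinearity \textbf{38} (2025).

\bibitem{CZNF} M. Coti Zelati and V. Navarro-Fern\'andez, \emph{Three-dimensional exponential mixing and ideal kinematic dynamo with randomized ABC flows}, arXiv:2407.18028.

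\bibitem{DD} J. DeWitt and D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.

\bibitem{FV} S. Friedlander and M.~M. Vishik, \emph{Instability criteria for the flow of an inviscid incompressible fluid}, Phys. Rev. Lett. \textbf{66} (1991).

\bibitem{Furstenberg} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. \textbf{108} (1963).

\bibitem{FK} H. Furstenberg and Y. Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. \textbf{46} (1983).

\bibitem{HPZZ} M. Hofmanov\'a, U. Pappalettera, R. Zhu and X. Zhu, \emph{Anomalous and total dissipation due to advection by solutions of randomly forced Navier--Stokes equations}, arXiv:2305.08090.

\bibitem{KW} A. Kumar and F. Weber, \emph{Mixing and small-scale formation in a passive divergence-free vector field}, arXiv:2605.12883.

\bibitem{LH} A. Lifschitz and E. Hameiri, \emph{Local stability conditions in fluid dynamics}, Phys. Fluids A \textbf{3} (1991).

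\bibitem{Luo} D. Luo, \emph{Enhanced dissipation for stochastic Navier--Stokes equations with transport noise}, arXiv:2111.12931.

\bibitem{LTZ} D. Luo, B. Tang and G. Zhao, \emph{An elementary approach to mixing and dissipation enhancement by transport noise}, arXiv:2402.07484.

\bibitem{Melzi} L. Melzi, \emph{Optimal mixing and enhanced dissipation for a smooth velocity field in any spatial dimension}, arXiv:2609.32535.

\bibitem{Pierre} R.~T. Pierrehumbert, \emph{Tracer microstructure in the large-eddy dominated regime}, Chaos Solitons Fractals \textbf{4} (1994).

\end{thebibliography}
\end{document}
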